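# Every convex polygon is quasi-periodic under the pentagram map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ovsienko, Schwartz and Tabachnikov proved that almost every convex polygon moves quasi-periodically under the pentagram map. We prove this for every convex polygon, by constructing global coordinates on the moduli space in which the map is a family of rotations. This determines all level sets of the monodromy invariants, including the singular ones. We also prove that for $n\ge7$ almost every invariant torus is non-resonant. So the dimension in their theorem is optimal, and there are no further independent first integrals.

## 1. Introduction

Fix $n\ge5$. Let $\mathcal K_n$ be the space of projective classes of labelled strictly convex $n$-gons. It is a connected real-analytic manifold of dimension $2n-8$. The pentagram map $T:\mathcal K_n\to\mathcal K_n$ sends $(v_i)$ to the polygon with vertices $(v_{i-1}v_{i+1})\cap(v_iv_{i+2})$. It preserves Schwartz's monodromy invariants $O_j,E_j$ [S3]. Put
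$$m=\lfloor n/2\rfloor,\qquad k=\lfloor (n-1)/2\rfloor,\qquad r=k-2,\qquad d=2r+1 .$$
Thus $d=n-4$ for odd $n$, and $d=n-5$ for even $n$.

### Previous results

- Schwartz [S2] proved that almost every point of $\mathcal K_n$ is recurrent.
- Ovsienko, Schwartz and Tabachnikov [OST] proved that almost every closed polygon lies on an invariant $d$-dimensional manifold with an invariant affine structure. In particular, almost every orbit in $\mathcal K_n$ lies on a finite union of $d$-tori.
- Soloviev [So] identified the dynamics of generic complex polygons, closed or twisted, with translations on Jacobians. Weinreich [W] extended the twisted case to algebraically closed fields of characteristic different from 2.
- Some special orbits are understood. For example, for odd $n$ and the symmetric labelling, Izosimov [I] proved that the convex fixed points are exactly the Poncelet polygons.

The general theorems above all exclude an exceptional set of polygons, and they bound the dimension of an orbit closure only from above. Schwartz [S3] conjectured that the monodromy invariants are a complete list of invariants, at least for twisted polygons.

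### New results

**Theorem A.** *There is a homeomorphism*
$$\Phi=(\zeta_{-r},\dots,\zeta_r):\mathcal K_n\to\mathbb C^d\qquad(n\text{ odd}),$$
$$\Phi=(\zeta_{-r},\dots,\zeta_r,s_0,s_\infty):\mathcal K_n\to\mathbb C^d\times\mathbb R^2\qquad(n\text{ even})$$
*with the following properties. Set $s_0=s_\infty=0$ for odd $n$, and call the fibres of $(|\zeta_j|,s_0,s_\infty)$ the* tori.

1. *The level sets of the monodromy invariants are exactly the fibres of $(|\zeta_j|,|s_0|,|s_\infty|)$. So every level set is one torus if $n$ is odd, and one, two or four tori if $n$ is even.*
2. *Every torus is a real-analytic submanifold, on which the arguments of the nonzero $\zeta_j$ are analytic coordinates. Its dimension is the geometric genus of the spectral curve.*
3. *$T$ acts by $\zeta_j\mapsto e^{2\pi i\tau_j}\zeta_j$ and $(s_0,s_\infty)\mapsto(s_0,-s_\infty)$, where the real numbers $\tau_j$ are constant on each torus.*

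In particular, **every** convex polygon is quasi-periodic, and hence recurrent.

**Theorem B.** *Let $n\ge7$. For almost every polygon in $\mathcal K_n$, the $T^2$-orbit is dense in its torus, which has dimension $d$.*

So the dimension $d$ in [OST] cannot be lowered. By continuity, every continuous $T$-invariant function on $\mathcal K_n$ is constant on all the tori. It is therefore a function of the monodromy invariants and, for even $n$, of the sign of $s_0$. The bound $n\ge7$ is sharp, because $T$ is periodic for $n=5,6$ [S1].

### Method

The main step is an oscillation theorem for convex polygons (Section 3). It shows that every spectral curve has the maximal number of real ovals. We then use one divisor point and one area for each oval. This strategy comes from the theory of periodic Jacobi matrices, KdV and dimers [vM, KP, KO]. The theorems of [KO] do not apply here, since our curves have a triple point and so are not Harnack curves.

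Viewing the rescaling symmetry as a splitting of a difference operator follows [I]. For generic polygons, the divisor calculations of Section 4 go back to [So]. Theorem B also uses Picard–Lefschetz theory and a theorem of André, stated in Section 6.

## 2. The monodromy

### 2.1 Corner invariants

Lift the vertices of $X\in\mathcal K_n$ to an $n$-periodic sequence $V_i\in\mathbb R^3$ with $\det(V_i,V_j,V_l)>0$ for $i<j<l<i+n$. These vectors span the edges of a convex cone $C$. There are positive periodic coefficients with
$$a_iV_{i-1}-b_iV_i+c_iV_{i+1}-d_iV_{i+2}=0.\tag{1}$$
The corner invariants of [S3, OST] are
$$x_{2i-1}=\frac{a_ic_{i-1}}{b_{i-1}b_i},\qquad x_{2i}=\frac{b_id_{i-1}}{c_{i-1}c_i}.\tag{2}$$
They are cross-ratios, and convexity puts them in $(0,1)$. For even $n$ define
$$s_0=\sum_{i=1}^n(-1)^i\log x_{2i-1}=\sum_{i=1}^n(-1)^i\log\frac{a_i}{c_i},\qquad s_\infty=\sum_{i=1}^n(-1)^i\log x_{2i}=\sum_{i=1}^n(-1)^i\log\frac{b_i}{d_i}.$$

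After a positive, possibly non-periodic, rescaling of the $V_i$, equation (1) becomes
$$V_{i+2}=V_{i+1}-x_{2i}V_i+x_{2i-2}x_{2i-1}x_{2i}V_{i-1}.\tag{3}$$
So the corner invariants determine the polygon, analytically. The following fact is due to Schwartz [S1, S2].

**Lemma 2.1.** *For $\epsilon>0$, the subset of $\mathcal K_n$ where $\prod x_j\ge\epsilon$ is compact.*

*Proof.* On this set all $x_j$ lie in $[\epsilon,1]$. Given a sequence of polygons, we may assume that the $x_j$ converge. Use (3), with $V_1,V_2,V_3$ the standard basis. Then all $V_i$ converge. In the limit, consecutive determinants are positive, all cyclically ordered determinants are nonnegative, and $V_{i+n}\in\mathbb R_{>0}V_i$. Hence the limit vectors run through the consecutive edges of a pointed polyhedral cone. They go around only once per period, since no cyclically ordered determinant is negative. So the limit is strictly convex. ∎

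### 2.2 A product formula

Throughout, $u=z-1$. Define
$$\ell_i=\frac{\det(V_{i-1},\,\cdot\,,V_{i+1})}{\det(V_{i-1},V_i,V_{i+1})},\qquad \Pi_i=V_i\,\ell_i,\qquad H_i(z)=I+u\Pi_i .$$
We have $\ell_i(V_i)=1$, $\ell_i(V_{i\pm1})=0$, and $\ell_i(V_j)<0$ at the other vertices. Consequently $\det H_i=z$, $H_i(z)^{-1}=H_i(1/z)$, and $\Pi_i\Pi_{i\pm1}=0$.

Define $\Psi_i$ for $i\in\mathbb Z$ by $\Psi_0=I$ and $\Psi_i=\Psi_{i-1}H_i$. Put
$$M(z)=\Psi_n=H_1\cdots H_n,\qquad N(z)=\frac{M(z)-I}{u},\qquad V_i(z)=\Psi_{i-1}V_i .$$
The matrix $N$ is polynomial in $z$, and $V_{i+n}(z)=MV_i(z)$.

The matrix $\Psi_i$ sends $V_{i-1},V_i,V_{i+1},V_{i+2}$ to $zV_{i-1}(z),zV_i(z),V_{i+1}(z),V_{i+2}(z)$. So for $z\ne0$, the map $\xi\mapsto(\psi_i)=(\xi V_i(z))$ identifies covectors with solutions of
$$z(a_i\psi_{i-1}-b_i\psi_i)+c_i\psi_{i+1}-d_i\psi_{i+2}=0,\tag{4}$$
and it identifies $M$ with the shift by $n$.

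Put $F(z)=\operatorname{tr}M(z)=\sum F_jz^j$ and $G(z)=\operatorname{tr}M(1/z)^{-1}=\sum G_jz^j$. Since $\Pi_i\Pi_{i\pm1}=0$, both have degree at most $m$. The characteristic polynomial of $M$ is
$$\chi(z,w)=w^3-F(z)w^2+z^nG(1/z)\,w-z^n .\tag{5}$$
With $w=1+u\mu$ we have $\chi=u^3\hat\chi$, where $\hat\chi(z,\mu)=\det(\mu-N(z))$.

The transfer matrices of (4) are triangular at $z=0$, and their inverses are triangular at $z=\infty$. This gives
$$F_0=\prod\frac{c_i}{d_i},\qquad G_0=\prod\frac{b_i}{a_i},\qquad F_0G_0=\prod x_j^{-1}>1 .\tag{6}$$

Equation (4) describes the twisted polygon with corner invariants $x_{2i-1}/z$ and $zx_{2i}$. By the definition of the monodromy invariants [OST, §2.6], up to the convention $M\leftrightarrow M^{-1}$,
$$F(z)=(O_nE_n^2)^{-1/3}\sum_{j=0}^mE_jz^j,\qquad G(z)=(O_n^2E_n)^{-1/3}\sum_{j=0}^mO_jz^j .$$
Thus the level sets of the monodromy invariants are the fibres of $\pi:X\mapsto(F,G)$.

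Reversing the order of the vertices exchanges $(z,w)$ with $(1/z,1/w)$, and $F$ with $G$. We use this symmetry to transfer statements from $z=0$ to $z=\infty$.

### 2.3 The limit $z\to0$

Put $z=t^2$ and $\psi_i=t^i\varphi_i$. Then (4) becomes
$$a_i\varphi_{i-1}+c_i\varphi_{i+1}=t\,(b_i\varphi_i+d_i\varphi_{i+2}).\tag{7}$$
Solving for $\varphi_{i-1}$ gives transfer matrices that are polynomial in $t$. Their product over a period has eigenvalues $t^n/w$. At $t=0$ it has the simple eigenvalue $0$, and the complementary invariant plane consists of the solutions of
$$a_i\varphi_{i-1}+c_i\varphi_{i+1}=0.\tag{8}$$

So as $z\to0$, one root $w$ of $\chi$ tends to $F_0$. For the other two roots, $w/t^n$ tends to the two multipliers of (8). In the variables $\varphi$, the invariant plane belonging to these two roots tends to the solution space of (8).

For odd $n$ the multipliers are nonzero, purely imaginary and opposite. For even $n$, the solution supported on the indices $i\equiv\varepsilon\pmod 2$ has multiplier
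$$y_\varepsilon=(-1)^m\prod_{i\not\equiv\varepsilon}a_i/c_i .$$
By (5), $y_0$ and $y_1$ are the roots of $F_0y^2-G_my+1$. Hence, for even $n$,
$$\kappa_0:=G_m^2/F_0=4\cosh^2(s_0/2),\qquad \kappa_\infty:=F_m^2/G_0=4\cosh^2(s_\infty/2).\tag{9}$$

### 2.4 The pentagram map

**Lemma 2.2.** *For every $z\in\mathbb C^*$, the formula*
$$\psi_i'=za_i\psi_{i-1}+c_i\psi_{i+1}=zb_i\psi_i+d_i\psi_{i+2}\tag{10}$$
*is an isomorphism from the solutions of (4) for $X$ to those for $TX$. It commutes with the shift by $n$.*

*Proof.* The vectors $V_i'=a_iV_{i-1}+c_iV_{i+1}=b_iV_i+d_iV_{i+2}$ lift $TX$, and $\psi_i'=\xi\Psi_iV_i'$. The vectors $V'_{i-1},V_i'$ span $\ker\ell_i$, and $V_{i+1}\in\ker\ell_i\cap\ker\ell_{i+2}$. So we can write
$$V_{i+1}=b_i'V_i'-a_i'V'_{i-1}=c_i'V'_{i+1}-d_i'V'_{i+2}.$$
The second equality is relation (1) for $TX$. Apply $\xi\Psi_i$ to the first expression and $\xi\Psi_{i+1}$ to the second. This gives
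$$\psi_{i+1}=b_i'\psi_i'-a_i'\psi'_{i-1},\qquad z\psi_{i+1}=c_i'\psi'_{i+1}-d_i'\psi'_{i+2}.$$
Thus $\psi'$ satisfies (4) for $TX$, and $\psi'$ determines $\psi$. ∎

## 3. An oscillation theorem

**Lemma 3.1.** *For each $z>0$, the matrix $N(z)$ has a simple real eigenvalue $\mu_*(z)$ with an eigenvector $p(z)$ in the interior of $C$. Both depend analytically on $z$, and the corresponding left eigenvector is positive on $C\setminus0$. The eigenvalue $\lambda=1+u\mu_*$ of $M$ is positive. It has strictly the largest modulus if $z<1$, and strictly the smallest if $z>1$. Finally,*
$$\det\big(p(z),V_i(z),V_{i+1}(z)\big)>0\qquad(1\le i\le n).\tag{11}$$

*Proof.* Let $0<z<1$. Then $H_iV_i=zV_i$, and $H_iV_j=V_j+(1-z)|\ell_i(V_j)|V_i$ for $j\ne i$. So each $H_i$ preserves $C$. Moreover, $MV_j$ is a nonnegative combination of the vertices with positive coefficients at $V_j$ and $V_{j+2}$. Hence $M$ sends $C\setminus0$ into the interior of $C$.

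The same holds for $M^{-1}$ when $z>1$, and for $2I-N(1)=2I-\sum\Pi_i$. The Perron–Frobenius theorem for cones now gives everything except (11).

For $0\le i\le n$, the vector $\Psi_i^{-1}p$ lies in the interior of $C$. For $z\ge1$ this holds because each $H_j^{-1}$ preserves the interior. For $z<1$, use $\Psi_i^{-1}p=\lambda^{-1}H_{i+1}\cdots H_np$. The determinant in (11) equals $z^{i-1}\det(\Psi_{i-1}^{-1}p,V_i,V_{i+1})$, so it is positive. ∎

The matrix $nI-N(1)$ is Glick's operator [G], which was identified as an infinitesimal monodromy in [AI].

Orient the plane $\mathbb R^3/\mathbb Rp(z)$ by $\det(p,\cdot,\cdot)$. Choose a positive basis, analytic in $z$, whose first vector is the image of $V_1$. Let $B(z)$ be the $2\times2$ matrix induced by $N(z)$, and put
$$\bar M=I+uB,\qquad f=B_{21},\qquad \Delta=(B_{11}-B_{22})^2+4B_{12}B_{21}.$$
Then $\det\bar M=z^n/\lambda>0$, and
$$\hat\chi=(\mu-\mu_*)\big((\mu-\tfrac12\operatorname{tr}B)^2-\tfrac14\Delta\big).\tag{12}$$
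The functions $\mu_*$, $\operatorname{tr}B$ and $\Delta$ depend only on $(F,G)$.

**Proposition 3.2.** *The polynomial $W(z)=\det(V_1,NV_1,N^2V_1)$ has exactly $d$ zeros in $\mathbb C^*$. They are simple and positive, say $z_{-r}<\dots<z_r$, and they are simple zeros of $f$. They lie in $d$ distinct compact components $I_{-r},\dots,I_r$ of the set $\{z>0:\Delta(z)\ge0\}$. On $I_j$, both eigenvalues of $\bar M$ have sign $(-1)^j$.*

*Proof.* **Upper bound.** We have $u^3W=z^n\det(M^{-1}V_1,V_1,MV_1)$. Modulo $V_1$, the vector $MV_1$ equals $H_2\cdots H_{n-1}V_1$. This has degree at most $k$ in $z$, because $\Pi_i\Pi_{i+1}=0$. Similarly,
$$zM^{-1}V_1=H_n(1/z)\cdots H_3(1/z)V_1$$
has degree at most $k$ in $1/z$. So if $W\not\equiv0$, it has at most $2k-3=d$ zeros in $\mathbb C^*$, counted with multiplicity.

Let $z>0$, and let $\beta$ be the characteristic polynomial of $B$. By Lemma 3.1, $\beta(N)V_1$ is a nonzero multiple of $p$. Therefore $W=\det(V_1,NV_1,\beta(N)V_1)$ equals $f$ times a nowhere vanishing analytic function.

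**Lower bound.** By (11), the angle between the images of $V_i(z)$ and $V_{i+1}(z)$ in the quotient plane lies in $(0,\pi)$. Let $\theta(z)$ be the sum of these angles for $1\le i\le n$. It is analytic, and $\theta(1)=2\pi$. The first column of $\bar M$ is a positive multiple of $(\cos\theta,\sin\theta)$. So $f$ is a positive multiple of $(\sin\theta)/u$.

By §2.3, as $z\to0$ the images of $t^{-i}V_i(z)$ converge, in a suitable positive basis, to a vector solution of (8) in which all successive angles are $\pi/2$. Now $n\pi/2>k\pi$, and the inequality $\theta>k\pi$ does not depend on the choice of positive basis. Hence $\theta>k\pi$ near $0$, and by symmetry also near $\infty$.

For $1\le j\le r$, the intermediate value theorem gives points $z_{-j}<1<z_j$ where $\theta=(j+2)\pi$. The analytic function $(\theta-2\pi)/u$ is negative near $0$ and positive near $\infty$, so it has a zero $z_0$, possibly equal to $1$. These are $d$ distinct zeros of $f$, and $f\not\equiv0$. By the upper bound they are simple, and they are all the zeros of $W$ in $\mathbb C^*$.

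In particular, $\theta\in\pi\mathbb Z$ only at $1$ and at the $z_j$. The intermediate value theorem then forces the stated ordering.

**The intervals.** Since $f(z_j)=0$, we have $\Delta(z_j)\ge0$. Since $\theta(z_j)=(|j|+2)\pi$ and $\det\bar M>0$, both eigenvalues of $\bar M(z_j)$ have sign $(-1)^j$. So $\operatorname{tr}\bar M$ vanishes somewhere between $z_j$ and $z_{j+1}$, and there $\Delta<0$.

For odd $n$, §2.3 gives $\Delta<0$ near $0$ and $\infty$. For even $n$, it shows that $\operatorname{tr}\bar M$ has sign $(-1)^m=-(-1)^r$ near $0$ and $\infty$. In both cases $\Delta$ is negative somewhere to the left of $z_{-r}$ and somewhere to the right of $z_r$. ∎

We call the $I_j$ the *gaps*. A gap is *closed* if it is a single point, and *open* otherwise. For $z>0$ put
$$L(z)=\big|\log|w_1/w_2|\big|,$$
where $w_1,w_2$ are the eigenvalues of $\bar M(z)$. Note that $L=0$ wherever $\Delta\le0$.

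## 4. The spectral curve and its divisors

### 4.1 The curve

The polynomial $\chi$ is irreducible. Otherwise, being monic in $w$ with constant term $-z^n$, it would have a root $w=cz^l$. Since $\chi(1,w)=(w-1)^3$, we would have $c=1$. On an interval where $\Delta<0$ this root must equal $\lambda$, so $\lambda\equiv z^l$. But $\lambda\to F_0$ at $0$ and $\lambda\to1/G_0$ at $\infty$. This forces $F_0=G_0=1$, contradicting (6).

Let $\Gamma$ be the compact Riemann surface of $\chi$, with its real structure, and let $g$ be its genus. The part $\Gamma^\circ$ over $z\in\mathbb C^*$ is the normalization of the plane curve $\{\hat\chi=0,\ z\ne0\}$. Let $Q_0$ and $Q_\infty$ be the unramified points $(z,w)=(0,F_0)$ and $(\infty,1/G_0)$.

**Proposition 4.1.**

**(a)** *The genus $g$ equals the number of open gaps. Over an open gap $I_j$, the eigenvalues of $B$ form a smooth real oval $\gamma_j$.*

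**(b)** *The only singular points of $\{\hat\chi=0,\ z\neq0\}$ are nodes, one over each closed gap. At a closed gap $\Delta$ has a double zero. Its other zeros are simple.*

**(c)** *Besides the gaps, $\{\Delta\ge0\}$ contains only an interval $(0,z_-]$ if $s_0\ne0$, and an interval $[z_+,\infty)$ if $s_\infty\ne0$. On these intervals $L\le|s_0|$ and $L\le|s_\infty|$ respectively.*

**(d)** *At the points over $z=0$ other than $Q_0$, the function $w\chi_w$ has exact order $z^{n+1/2}$ if $n$ is even and $s_0=0$. Otherwise it has exact order $z^n$.*

*Proof.* By §2.3, the discriminant of $\chi$ has order $n+\epsilon_0$ at $0$ and degree $3n-\epsilon_\infty$. Here $\epsilon_0\ge1$ if $n$ is even and $s_0=0$, and $\epsilon_0=0$ otherwise. The same holds for $\epsilon_\infty$. The discriminant of $\hat\chi$ is that of $\chi$ divided by $u^6$, so it has $2n-6-\epsilon_0-\epsilon_\infty$ zeros in $\mathbb C^*$.

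Let $e_0,e_\infty\in\{0,1\}$ be the total ramification of $z$ over $0$ and $\infty$. For odd $n$ both equal $1$. For even $n$ we have $e_0\le\epsilon_0$ and $e_\infty\le\epsilon_\infty$. Let $\delta$ be the sum of the delta invariants of the singular points of the plane curve. The Riemann–Hurwitz formula gives
$$2g+4=(2n-6-\epsilon_0-\epsilon_\infty-2\delta)+e_0+e_\infty\le 2d+4-2\delta .$$

Now put $Y=w^2/z^n$. Its divisor is $n(Q_\infty-Q_0)$, so $dY/Y$ has exactly $2g$ zeros. Suppose that the compact components of $\{\Delta\ge0\}$ consist of $g'$ nondegenerate intervals and $c'$ points.

Each of the intervals gives a separate circle in $\Gamma(\mathbb R)$, on which the real function $Y$ has at least two critical points. So $g'\le g$. Each of the points is a multiple zero of $\Delta$, and so gives a singular point by (12). So $c'\le\delta$. With Proposition 3.2 we obtain
$$d\le g'+c'\le g+\delta\le d .$$

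All these inequalities are therefore equalities. A zero of $\Delta$ of order $\nu$ contributes $\lfloor\nu/2\rfloor$ to $\delta$, so (a) and (b) follow. For even $n$ we also get $\epsilon_0=e_0$, which gives (d).

Finally, the gaps are the only compact components, and all zeros of $dY/Y$ lie on the ovals. A component $(0,z_-]$ can occur only for even $n$, and it does occur if $s_0\neq0$. Over it, the eigenvalues of $B$ form an arc along which $Y$ is strictly monotone, with limits $y_0^2$ and $y_1^2$. This forces $s_0\ne0$ and $L\le|s_0|$. The same argument applies at $\infty$. ∎

### 4.2 The divisors

Locally on $\Gamma^\circ$, choose a holomorphic nowhere vanishing left eigenvector $\xi$ of $N$, and put $\psi_i=\xi V_i(z)$. Let $D_i$ be the zero divisor of $\psi_i$ on $\Gamma^\circ$. The ratios $\psi_i/\psi_j$ are meromorphic functions on $\Gamma$.

**Lemma 4.2.** *Each $D_i$ consists of exactly one point on each oval, with multiplicity one. Every divisor of this form is the only effective divisor in its class.*

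*Proof.* A cyclic relabelling conjugates $N$ by $\Psi_{i-1}$, so it suffices to treat $D_1$. If $\xi V_1=0$, then $W(z)=0$, so $z=z_j$ for some $j$. By Lemma 3.1, $\mu\ne\mu_*$. Near such a point, $\xi$ is therefore a left eigenvector $(\xi_1,\xi_2)$ of $B$, with $\psi_1=\xi_1$ and
$$\frac{\xi_1}{\xi_2}=\frac{f}{\mu-B_{11}}=\frac{\mu-B_{22}}{B_{12}}.$$

Suppose $I_j$ is open. Then $\xi_1$ can vanish only at the point $q_j=(z_j,B_{22}(z_j))$ of $\gamma_j$. If $B_{11}\ne B_{22}$ there, then $z$ is a local coordinate, and the first expression has a simple zero. Otherwise $z_j$ is an endpoint of the gap, $\mu$ is a local coordinate, and $4B_{12}f'=\Delta'\neq0$ at $z_j$. Then the second expression has a simple zero.

Suppose $I_j$ is closed. At $z_j$ we have $f=\Delta=\Delta'=0$ and $f'\ne0$. This forces $B(z_j)$ to be scalar. Write $B=B(z_j)+(z-z_j)\tilde B$. Since $\Delta''(z_j)<0$, the real matrix $\tilde B(z_j)$ has nonreal eigenvalues. So $(0,1)$ is not one of its left eigenvectors, and $\xi_1\ne0$ on both branches of the node.

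For the last claim, let $D$ have one point on each oval. A nonzero real holomorphic differential has an even number of zeros on each oval. If it vanished on $D$, it would have at least $2g>2g-2$ zeros. Since $D$ is real, no nonzero holomorphic differential vanishes on $D$. The Riemann–Roch theorem gives $h^0(D)=1$. ∎

**Lemma 4.3.** *There are points $P_i,R_i\in\Gamma$, depending only on $i$ modulo $2$, such that*
$$\operatorname{div}z=Q_0+P_0+P_1-Q_\infty-R_0-R_1,$$
$$\operatorname{div}(\psi_{i+1}/\psi_i)=D_{i+1}-D_i+P_i-R_i.\tag{13}$$
*We have $P_0=P_1$ exactly when $s_0=0$, and $R_0=R_1$ exactly when $s_\infty=0$. If $s_0\ne0$, then $w/z^m=y_i$ at $P_i$. So the sign of $s_0$ determines the labelling of the $P_i$, and conversely. The same holds for $s_\infty$ and the $R_i$.*

*Proof.* By symmetry it suffices to work over $z=0$. At $Q_0$, normalize the $\psi_i$ to be regular and not all zero. Equation (4) gives $c_i\psi_{i+1}=d_i\psi_{i+2}$ there, so none of them vanishes.

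At any other point over $0$, expand in $t=\sqrt z$. Normalize the $\varphi_i$ to be regular and not all zero at $t=0$. Then $\varphi_i(0)$ solves (8).

Suppose that no $\varphi_i(0)$ vanishes, which is automatic for odd $n$. Then $\psi_{i+1}/\psi_i$ has exact order $t$. So the point is ramified, and each ratio has a simple zero there. For even $n$ we also get $y_0=y_1$, that is, $s_0=0$. We call this point $P_0=P_1$.

Otherwise $n$ is even, and $\varphi_i(0)\ne0$ exactly for the indices of one parity $\varepsilon$. For these indices put $\varrho_i=\lim_{t\to0}\varphi_{i+1}/(t\varphi_i)$, a periodic sequence. The coefficient of $t$ in (7) gives
$$\varrho_i=\frac{a_ic_{i-1}}{c_ia_{i-1}}\,\varrho_{i-2}+\frac{b_i}{c_i}\,(1-x_{2i+1}x_{2i+2}).$$
The last term is positive. Iterating over a period gives $(1-e^{\pm s_0})\varrho_i>0$. Hence $s_0\ne0$, so the point is unramified, and every $\varrho_i$ is nonzero.

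Thus $\psi_{i+1}/\psi_i$ has a simple zero for $i\equiv\varepsilon$, and it is finite and nonzero for $i\not\equiv\varepsilon$. At this point $w/z^m=y_\varepsilon$. We call it $P_\varepsilon$. ∎

**Lemma 4.4.**

**(a)** *A polygon in $\mathcal K_n$ is determined by $F,G,s_0,s_\infty$ and the class of $D_1$.*

**(b)** *$T$ preserves $F$, $G$ and $s_0$, and it reverses the sign of $s_\infty$. Moreover,*
$$D_1(TX)\sim D_1(X)+Q_0-R_0 .$$
*Consequently $T^2$ adds the class $\sigma=2Q_0-R_0-R_1$ to $D_1$.*

*Proof.* (a) By (13), the data determine the class of every $D_i$. By Lemma 4.2 they determine $D_i$ itself. So they determine each function $\psi_{i+1}/\psi_i$ up to a constant factor.

For generic $z$, the three eigenvectors span the solutions of (4). Hence (4) is determined up to rescaling its unknowns and its equations. The corner invariants (2) do not change under such rescalings.

(b) By Lemma 2.2, the matrices $M$ for $X$ and $TX$ are holomorphically conjugate over $\mathbb C^*$, and hence so are the matrices $N$. So the curve is preserved, and the zero divisor of $\psi_i'$ on $\Gamma^\circ$ is $D_i'=D_i(TX)$.

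Write $\partial$ for the part of the divisor of a function that lies over $z=0,\infty$. Lemma 4.3 gives $\partial(z\psi_{i-1}/\psi_{i+1})=Q_0-Q_\infty$. By (10), each of $\psi_i'/\psi_{i+1}$ and $\psi_i'/\psi_{i+2}$ therefore has exactly one pole over $0,\infty$, a simple pole at $Q_\infty$.

All the $D_j$ and $D_j'$ have degree $g$. So each of these two functions also has exactly one zero over $0,\infty$. Their quotient has $\partial=P_{i+1}-R_{i+1}$. Hence
$$\partial(\psi_i'/\psi_{i+1})=P_{i+1}-Q_\infty,\qquad\partial(\psi_i'/\psi_{i+2})=R_{i+1}-Q_\infty .$$
It follows that $\partial(\psi'_{i+1}/\psi_i')=P_i-R_{i+1}$. So $T$ keeps the labels of the $P_i$ and swaps those of the $R_i$, which gives the statement about $s_0$ and $s_\infty$. Finally,
$$D_i'\sim D_{i+1}+Q_\infty-P_{i+1}\sim D_i+Q_\infty+R_i-P_0-P_1\sim D_i+Q_0-R_{i+1}.\qquad∎$$

## 5. Proof of Theorem A

### 5.1 Actions

Define
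$$A_j=\int_{I_j}\frac{L(z)}{|z^2-1|}\,dz .$$
The integrand is bounded, because $w=1+u\mu$. The number $A_j$ depends only on $(F,G)$, and it vanishes exactly when $I_j$ is closed.

Let $\mathcal B$ be the real affine space of pairs $(F,G)$ of degree at most $m$ for which (5) vanishes to order at least three at $(1,1)$. It contains $\pi(\mathcal K_n)$. A tangent vector has the form
$$\dot\chi=-\dot F(z)w^2+z^n\dot G(1/z)w,$$
subject to $\dot F=O(u^2)$ and $\dot F-z^n\dot G(1/z)=O(u^3)$. So $\dim\mathcal B=2m-3$. This equals $d$ for odd $n$ and $d+2$ for even $n$.

A thin complex neighbourhood of $I_j$ contains exactly two zeros of $\Delta$, counted with multiplicity. For nearby polygons, the gap $I_j$ stays in this neighbourhood and its endpoints are these two zeros. A thin loop around $I_j$ lifts to a closed loop on the second factor of (12). Collapsing the loop gives
$$A_j=\pm\oint\log\big((-1)^jw\big)\,\frac{dz}{z^2-1},\tag{14}$$
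with a locally constant sign. So $A_j$ is continuous on $\mathcal K_n$. Near each point $\pi(X)$, formula (14) extends it analytically to $\mathcal B$.

**Proposition 5.1.** *For every $X\in\mathcal K_n$, the functions $A_j$, together with $\kappa_0$ and $\kappa_\infty$ if $n$ is even, define an immersion of $\mathcal B$ at $\pi(X)$.*

*Proof.* Let $\dot\chi$ be a real tangent vector that annihilates these functions. On $\Gamma$ consider
$$\eta=\frac{\dot w}{w}=-\frac{\dot\chi}{w\chi_w},\qquad \Omega=\frac{\eta\,dz}{z^2-1}=-\frac{(\dot\chi/u^3)\,dz}{(z+1)\,w\,\hat\chi_\mu}.$$
Here $\dot\chi/u^3$ is a polynomial in $z$ and $\mu$. By (14), $\Omega$ has zero period around every gap.

**Poles.** At smooth points of the plane curve, $dz/\hat\chi_\mu$ is regular. At a node, the vanishing of the period says that $\dot\chi/u^3$ vanishes there. So $\Omega$ is regular on both branches.

The function $\eta$ is regular at $Q_0$. At $P_i$ we have $\dot\chi=O(z^n)$. By Proposition 4.1(d), $\eta$ is regular there too, except possibly when $n$ is even and $s_0=0$. In that case $y=y_0=y_1$ satisfies $y=2/G_m$ and $y^2=1/F_0$. So the value of $\dot\chi/z^n$ at $P_0$ is
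$$-\dot F_0y^2+\dot G_my=\dot\kappa_0/\kappa_0=0,$$
and again $\eta$ is regular.

By symmetry, $\Omega$ is regular over both $0$ and $\infty$. Its polar divisor is therefore bounded by the zero divisor of $z+1$, which has degree $3$. So if $\Omega\ne0$, it has at most $2g+1$ zeros.

**Zeros.** The real form $\Omega$ has zero integral over each oval, so it has at least $2g$ zeros on the ovals.

If $P_0=P_1$, then $dz$ vanishes there, and so does $\Omega$. If $P_0\ne P_1$, then $\dot\kappa_0=0$ gives $\dot y_0/y_0=\dot y_1/y_1$, that is, $\eta(P_0)=\eta(P_1)$. Along the real arc over $[0,z_-]$ from $P_0$ to $P_1$, the form $dz$ has opposite signs at the two ends. So $\Omega$ vanishes somewhere on this closed arc.

The same argument gives one more zero at the end $z=\infty$. We have found $2g+2$ zeros, so $\Omega=0$. Since $\chi$ is irreducible and $\dot\chi$ has degree at most $2$ in $w$, we conclude that $\dot\chi=0$. ∎

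**Lemma 5.2.** *The map $(A_j,s_0,s_\infty)$ is proper on $\mathcal K_n$.*

*Proof.* Take a sequence of polygons on which this map is bounded. By Proposition 4.1(c), the integrals of $L$ over $[2,3]$ and over $[\frac13,\frac12]$ are bounded. By (6) and Lemma 2.1, it suffices to show that $(F,G)$ is bounded.

Suppose not. After dividing by its norm and passing to a subsequence, $(F,G)$ converges to a nonzero pair $(F^*,G^*)$.

Suppose $F^*\ne0$, and take $z\in[2,3]$ with $F^*(z)\ne0$. By (5), exactly one root $w$ tends to infinity and the other two stay bounded. The large root is not $\lambda$, which has the smallest modulus. So $L(z)\to\infty$ for all but finitely many $z\in[2,3]$. This contradicts Fatou's lemma.

If $G^*\ne0$, use the symmetric argument on $[\frac13,\frac12]$. ∎

### 5.2 Angles

Let $\mathcal H$ be the real vector space of polynomials
$$h=w^2h_1(z)+z^nw\,h_2(1/z)$$
such that $h_1,h_2$ have degree at most $k$ and zero constant term, and $h$ vanishes to order at least two at $(1,1)$. This space does not depend on the polygon, and $\dim\mathcal H\ge2k-3=d$. The function $\hat h=h/u^2$ is a polynomial in $z$ and $\mu$. Put
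$$\omega_h=\frac{h\,dz}{zw\chi_w}=\frac{\hat h\,dz}{zw\hat\chi_\mu}.$$

At $Q_0$ we have $h=O(z)$. At $P_i$ we have $h=O(z^{n+1/2})$ for odd $n$, and $h=O(z^{n+1})$ for even $n$. By Proposition 4.1(d) and symmetry, $\omega_h$ is regular over $0$ and $\infty$. So $\omega_h$ is holomorphic on $\Gamma$ whenever $\hat h$ vanishes at all the nodes.

Write $I_j=[\bar z-\rho,\bar z+\rho]$. Near $I_j$ we have
$$\Delta=\big(\rho^2-(z-\bar z)^2\big)\,e(z)^2,$$
where $e>0$. The quantities $\bar z$, $\rho$ and $e$ depend continuously on the polygon, including at $\rho=0$. Parametrize the oval, or the node, by
$$z=\bar z+\rho\cos\vartheta,\qquad\mu=\tfrac12\operatorname{tr}B(z)+\tfrac12\rho\,e(z)\sin\vartheta .$$
By (12), on an oval we have $\omega_h=K_{h,j}(\vartheta)\,d\vartheta$, where
$$K_{h,j}=-\frac{\hat h}{zw\,(\mu-\mu_*)\,e}.$$
This formula also defines $K_{h,j}$ for a closed gap. It is then a constant, which vanishes exactly when $\hat h$ vanishes at the node. In all cases $K_{h,j}$ is jointly continuous in $\vartheta$ and the polygon.

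Consider the period map
$$\mathcal H\to\mathbb R^d,\qquad h\mapsto\Big(\int_0^{2\pi}K_{h,j}\,d\vartheta\Big)_j .$$
An element of its kernel gives a holomorphic differential with at least two zeros on each of the $g$ ovals, and so is zero. Hence the period map is an isomorphism.

Let $h^{(j)}$ be the preimages of the standard basis vectors. They depend continuously on the polygon. The forms $\omega_{h^{(j)}}$ for the open gaps are the basis of holomorphic differentials on $\Gamma$ dual to the ovals.

Let $\vartheta_l$ be the parameter of the point $q_l$ of $D_1$ on $\gamma_l$. If $I_l$ is closed, choose $\vartheta_l$ arbitrarily. For an open gap $I_j$, put
$$\alpha_j=\sum_{l=-r}^r\int_0^{\vartheta_l}K_{h^{(j)},\,l}\,d\vartheta\ \in\mathbb R/\mathbb Z .$$
The closed gaps contribute zero. So $(\alpha_j)$ is the Abel map of $D_1$, with base points that depend only on $(F,G)$. Define
$$\zeta_j=A_je^{2\pi i\alpha_j}\ \text{ if $I_j$ is open},\qquad\zeta_j=0\ \text{ if $I_j$ is closed}.$$

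Each $\zeta_j$ is continuous. Where $I_j$ is closed, this follows from the continuity of $A_j$. Where $I_j$ is open, consider each term of $\alpha_j$. If $I_l$ is open, then $\vartheta_l$ is continuous modulo $2\pi$. If $I_l$ is closed, the integrand tends uniformly to zero as we approach the given polygon.

### 5.3 Conclusion

The continuous map $\Phi$ is locally injective. Indeed, suppose that two polygons near a given one have the same image. By (9) and Proposition 5.1, they have the same $(F,G)$. By Abel's theorem, their divisors $D_1$ are equivalent. By Lemma 4.4(a), they coincide.

The source and target of $\Phi$ both have dimension $2n-8$. By invariance of domain, $\Phi$ is a local homeomorphism. It is proper by Lemma 5.2, so it is a covering. The source is connected and the target is simply connected, so **$\Phi$ is a homeomorphism**.

*Part 1.* By Proposition 5.1, $(F,G)$ is locally constant on each torus, and hence constant. Conversely, $(F,G)$ determines $A_j$, $|s_0|$ and $|s_\infty|$. For even $n$, the map $T$ reverses $s_\infty$, and a cyclic shift of the labels reverses both $s_0$ and $s_\infty$. Both maps preserve $(F,G)$. So all choices of sign belong to the same level set.

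*Part 2.* Fix a torus. Its dimension is the number of open gaps, which is $g$. The Abel map from the product of the ovals to $\mathbb R^g/\mathbb Z^g$ is a local analytic diffeomorphism, because no nonzero holomorphic differential vanishes at a point of every oval.

By (13), each $D_i$ therefore depends analytically on $(\alpha_j)$. So does the function $\psi_{i+1}/\psi_i$, once it is normalized to equal $1$ at $Q_0$. As in Lemma 4.4(a), the corner invariants are then analytic in $(\alpha_j)$. This parametrization of the torus is an immersion, because the points $q_j=(z_j,B_{22}(z_j))$ are analytic functions on $\mathcal K_n$.

*Part 3.* The map $T$ preserves the $A_j$. By Lemma 4.4(b), on a fixed torus the vector $\alpha(TX)-\alpha(X)$ is constant modulo the period lattice of $\Gamma$. So it takes only countably many values. It is continuous and the torus is connected, so it is constant. ∎

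## 6. Proof of Theorem B

We use the following result [A, Theorem 3]; see also [ACZ] and [BC, §4].

**André's theorem.** *Let $\mathcal A\to U$ be an abelian scheme over a smooth connected complex variety, with no fixed part over any finite étale cover. Let $\sigma$ be a section whose multiples are Zariski dense. Fix a basis of invariant differentials over $\mathbb C(U)$. Then the coordinates of a local logarithm of $\sigma$ are algebraically independent over the field generated over $\mathbb C(U)$ by the periods.*

Assume $n\ge7$. In the complexification $\mathcal B_{\mathbb C}$, let $U'$ be the Zariski open set where $F_0G_0\ne0$ and, for even $n$, $\kappa_0,\kappa_\infty\ne4$. Over $U'$, the curves $\hat\chi=0$ are completed over $z=0,\infty$ by smooth discs that vary holomorphically. Let $U\subset U'$ be the Zariski open set where the completed curve is smooth.

By Proposition 4.1, $\mathcal K^\circ=\pi^{-1}(U)$ is the set where all $\zeta_j\ne0$ and, for even $n$, $s_0s_\infty\ne0$. Its complement is a proper analytic subset, so $\mathcal K^\circ$ has full measure. By Theorem A, Proposition 5.1 and the value of $\dim\mathcal B$, the map $\pi:\mathcal K^\circ\to\mathcal B$ is open.

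Let $\mathcal J\to U$ be the family of Jacobians. It has relative dimension $d$, and $\sigma=2Q_0-R_0-R_1$ is a section. We also use the surface $S=\{(z,\mu):zw\ne0\}$.

**Lemma 6.1.** *The generic fibre of $\mathcal J$ has no nonzero proper abelian subvariety defined over $\mathbb C(U)$. Moreover, $\mathcal J$ has no fixed part over any finite cover.*

*Proof.* Let $S'\subset S$ be the Zariski open set of points at which the functions $\dot\chi/u^3$, for $\dot\chi$ tangent to $\mathcal B_{\mathbb C}$, realize every 1-jet.

We claim that for each $j$ there is a polygon whose only closed gap is $I_j$ and whose node lies in $S'$. For even $n$ we also require $s_0,s_\infty>0$. Theorem A gives polygons that satisfy all the conditions except possibly the one on the node.

For $n\ge8$, use the tangent vectors $u^3w^2$, $u^4w^2$ and $u^2w(w-z^{n-2})$. Dividing by $u^3w^2$ gives
$$1,\qquad u,\qquad \frac{w-z^{n-2}}{uw}.$$
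The last function has $\mu$-derivative $z^{n-2}/w^2\neq0$. So $S'=S$.

For $n=7$, use $u^3wz^4$, $u^3w^2$ and $u^2w(w-z^5)$. Put $v=(w/z^4-1)/u$, so that $(z,v)$ are coordinates on $S$. Dividing by $u^3wz^4$ gives $1$, $1+uv$ and $v-1$. So $S'\supset\{v\ne0\}$. For $j=\pm1$ the node has $w<0$, and hence $v\ne0$.

For $n=7$ and $j=0$, start from the regular heptagon. By dihedral symmetry $B(1)$ is scalar, so $I_0=\{1\}$. Put $c=\cos(2\pi/7)$. Applying $N(1)=\sum\Pi_i$ to the centre gives $\mu_*(1)=-7c/(1-c)$. Since $\operatorname{tr}N(1)=7$, the node has $\mu=7/(2-2c)$, and so $v=\mu-4\ne0$. Now perturb the heptagon so that only $\zeta_0$ vanishes. This proves the claim.

Consider the pairs $(b,p)\in\mathcal B_{\mathbb C}\times S'$ such that the curve of $b$ is singular at $p$. They form an affine bundle over $S'$, and hence an irreducible variety. Let $Z$ be the Zariski open subset where $b\in U'$ and $p$ is a node and the only singular point. Then $Z$ is connected.

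At a point of $Z$, the discriminant hypersurface is smooth, and there is a vanishing cycle defined up to sign. By the claim, every $\gamma_j$ is such a vanishing cycle, obtained by letting $A_j\to0$. Since $Z$ is connected, the classes $\gamma_j$ are conjugate up to sign under the monodromy of $U$.

An abelian subvariety defined over $\mathbb C(U)$ gives a monodromy-invariant decomposition
$$H_1(\Gamma,\mathbb Q)=\mathcal L\oplus\mathcal L^\perp .$$
The Picard–Lefschetz transformation $x\mapsto x\pm\langle x,\gamma_j\rangle\gamma_j$ preserves both summands. So each $\gamma_j$ lies in one of them. By conjugacy they all lie in the same one.

The $d$ classes $\gamma_j$ are linearly independent by §5.2, and they are pairwise orthogonal. A symplectic subspace containing them must be all of $H_1$. This proves the first statement.

The largest isotrivial abelian subvariety of the geometric generic fibre is Galois invariant, so it is zero or everything. It is not everything, because a Picard–Lefschetz transformation has infinite order. ∎

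**Lemma 6.2.** *The section $\sigma$ is not torsion.*

*Proof.* Take a general point of $U$, with polynomial $\chi$, and consider the pencil
$$\chi+c\,u^3w^2,\qquad c\in\mathbb C .$$
The polynomial $G$ is constant along this pencil. Since $m\ge3$, we may add any multiple of $(z-1)^m$ to $G$ and stay in $\mathcal B_{\mathbb C}$. So we may assume that none of $G_0,\dots,G_m$ equals $0$ or $\pm1$.

We first show that every member of the pencil is irreducible. As in §4.1, a reducible member has a root $w=z^l$, and then
$$F=z^l+z^{n-l}G(1/z)-z^{n-2l}.$$
None of the $m+1$ terms coming from $G$ can cancel. Since $F$ is a polynomial of degree at most $m$, this forces $l=n-m$.

For odd $n$ the term $z^{m+1}$ then survives, which is impossible. For even $n$ the formula determines $F$ from $G$. But then $m\ge4$, and we may add any multiple of $u^4$ to $F$. So a general pencil misses this value of $F$.

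Now suppose that $\nu\sigma=0$ for some integer $\nu\geq1$. The members of the pencil are the fibres of the regular function $c=-\hat\chi/w^2$ on $S$. The generic member has function field $\mathbb C(z,w)$. So there is a rational function $\Xi$ on $S$ whose divisor on the generic member is $\nu\sigma$.

Since $\sigma$ is supported over $z=0,\infty$, the divisor of $\Xi$ on $S$ is supported on fibres of $c$. These fibres are reduced and irreducible. After dividing $\Xi$ by a rational function of $c$, we may therefore assume that it is a unit of $\mathbb C[z^{\pm1},\mu,w^{-1}]$.

Every such unit is a constant times $z^aw^b$. Its orders at $Q_0$ and $Q_\infty$ are $a$ and $-a$. The corresponding coefficients of $\nu\sigma$ are $2\nu$ and $0$, which is a contradiction. ∎

The identity component of the Zariski closure of $\mathbb Z\sigma$ in the generic fibre is an abelian subvariety defined over $\mathbb C(U)$. By Lemmas 6.1 and 6.2, it is the whole fibre. So André's theorem applies.

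Locally on $\mathcal K^\circ$, let $\varpi\in\mathbb R^d$ be a continuous lift of the rotation vector $\alpha(T^2X)-\alpha(X)$. By Lemma 4.4(b),
$$\varpi=\Lambda\,\mathcal P^{-1}.$$
Here $\Lambda$ is a local logarithm of $\sigma$, and $\mathcal P$ is the matrix of periods of an algebraic basis of differentials over the cycles $\gamma_j$. Both are holomorphic functions of $\pi(X)$.

Let $0\ne\mathbf k\in\mathbb Z^d$. Suppose that $\mathbf k\cdot\varpi$ is constant on a nonempty open subset of $\mathcal K^\circ$. Since $\pi$ is open, $\mathbf k\cdot\Lambda\mathcal P^{-1}$ is constant on an open subset of $\mathcal B$, and hence on a complex open subset of $U$. This is a nontrivial affine relation among the coordinates of $\Lambda$ over the field of periods. It contradicts André's theorem.

So the analytic function $\mathbf k\cdot\varpi$ is nowhere locally constant, and the set where it takes integer values has measure zero. Take the union over all $\mathbf k$. For almost every polygon, the numbers $1,\varpi_{-r},\dots,\varpi_r$ are then linearly independent over $\mathbb Q$. By Kronecker's theorem, the $T^2$-orbit of such a polygon is dense in its $d$-dimensional torus. ∎
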